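\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{maincorol}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Ground state conjecture in dimension 3]{Scattering below the ground state for nonradial solutions of the focusing, energy-critical Schr\"odinger equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

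\begin{document}

\begin{abstract}
This paper concerns the focusing quintic Schr\"odinger equation in space dimension $3$, with no symmetry assumption. We prove that every solution whose energy and $\hdot$ norm are smaller than those of the ground state is global and scatters. This settles the ground state conjecture of Kenig and Merle in the one dimension where it remained open. The main observation is that below the ground state the virial is positive in each direction separately. This allows us to use interaction Morawetz weights with a degenerate Hessian, although the equation is focusing.
\end{abstract}

\maketitle

\section{Introduction}
We consider the Cauchy problem for the focusing quintic Schr\"odinger equation on $\RR^3$:
\begin{equation}
\label{CP}
i\partial_tu+\Delta u+|u|^4u=0,\qquad u_{\restriction t=0}=u_0\in\hdot(\RR^3).
\end{equation}
By \cite{CW90} (see also \cite[Section 2]{KM06}), there is a unique maximal solution $u\in C^0((T_-,T_+),\hdot)$ such that $u\in L^{10}_{t,x}$ and $\nabla u\in L^2_tL^6_x$ on compact time intervals. It depends continuously on $u_0$ and conserves the energy
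$$E(u)=\frac12\int|\nabla u|^2-\frac16\int|u|^6,$$
as well as the $L^2$ norm when this is finite. If $u\in L^{10}([0,T_+)\times\RR^3)$, then $T_+=+\infty$ and $u$ \emph{scatters} forward in time, that is, $e^{-it\Delta}u(t)$ converges in $\hdot$ as $t\to+\infty$. This is the case for small data. The equation, the energy and the $\hdot$ norm are invariant under $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$. The ground state
$$W=\Big(1+\frac{|x|^2}{3}\Big)^{-1/2}$$
is a stationary solution, and hence does not scatter.

Our starting point is the work \cite{DKM12} of Duyckaerts, Kenig and Merle on the wave equation $\partial_t^2u-\Delta u=u^5$ in $\RR^3$, where bounded radial solutions are decomposed, along a sequence of times, into radiation and rescaled copies of $W$. The basis of that theory is the theorem of Kenig and Merle \cite{KM08} that solutions below $W$ scatter. For the wave equation the program is now far advanced. The decomposition holds for all times in the radial case \cite{DKM13}, and along a sequence of times without symmetry \cite{DJKM17}. For global solutions, Chen, Holmer and Shen \cite{CHS26} obtain it along a subsequence of any sequence of times.

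For the Schr\"odinger equation \eqref{CP} without symmetry, the first step of this program was still missing. Kenig and Merle \cite{KM06} proved scattering below the ground state for radial solutions in dimensions $3$, $4$ and $5$, and conjectured that the radial assumption is unnecessary. This was confirmed by Killip and Visan \cite{KV10} in dimensions at least $5$, and by Dodson \cite{Do19} in dimension $4$. In dimension $3$, a reduction to several scenarios and a rigidity result in a finite mass case were given recently by Chung and Han \cite{CH26}, but to our knowledge the conjecture has remained open. We prove it here.

\begin{theo}[Scattering below the ground state]
\label{T:main}
Let $u_0\in\hdot(\RR^3)$ satisfy
\begin{equation}
\label{below}
E(u_0)<E(W),\qquad \|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}.
\end{equation}
Then the solution $u$ of \eqref{CP} is global, belongs to $L^{10}(\RR\times\RR^3)$, and scatters in both time directions.
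\end{theo}

Theorem \ref{T:main} follows from a rigidity result with no size restriction. We say that $u$ has the \emph{compactness property} on $[0,T_+)$ if there exist $\lambda(t)>0$ and $x(t)\in\RR^3$ such that the set
\begin{equation}
\label{defK}
\KKK=\Big\{\lambda(t)^{1/2}u\big(t,x(t)+\lambda(t)\,\cdot\big),\ t\in[0,T_+)\Big\}
\end{equation}
has compact closure in $\hdot$. For a real function $f\in\hdot$ and a unit vector $e$, we define the virial in the plane orthogonal to $e$:
$$V_e(f)=\int\big(|\nabla f|^2-|\partial_ef|^2\big)-\frac23\int f^6.$$

\begin{theo}[Rigidity]
\label{T:rigidity}
Let $u$ be a solution of \eqref{CP} with the compactness property on $[0,T_+)$. Then
$$\inf_{t\in[0,T_+)}\ \inf_{|e|=1}V_e(|u(t)|)\leq0.$$
\end{theo}

Note that $V_e(W)=0$ for all $e$. Theorem \ref{T:rigidity} also gives a scattering criterion that does not involve the energy.

\begin{maincorol}
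\label{C:kinetic}
Let $u$ be a solution of \eqref{CP} such that
$$\sup_{t\in(T_-,T_+)}\|\nabla u(t)\|^2_{L^2}<\frac{2\sqrt2}{3}\,\|\nabla W\|^2_{L^2}.$$
Then $u$ is global and scatters in both time directions.
\end{maincorol}

\begin{remark}
One expects Corollary \ref{C:kinetic} to hold with $1$ in place of $2\sqrt2/3\approx0.94$, as it does in higher dimensions. We do not prove this, nor do we classify the solutions with $E(u)=E(W)$.
\end{remark}

The difficulty of dimension $3$ is the following. Since the center $x(t)$ is not controlled, one uses an interaction Morawetz functional \cite{CKSTT04}, with a weight $a(y-x)$. For a focusing equation the natural weight is $a=|x|^2$, and it has to be truncated. In dimensions at least $4$, the mass of the solution in a ball of radius $r$ grows at most logarithmically, and the truncation error is small. In dimension $3$ this mass can grow like $r$, as it does for $W$, and the error is as large as the main term. The weight $a=|x|$ can be truncated, and this is done in the defocusing case \cite{CKSTT08,KV12}. However, its Hessian has rank $2$, so that only two derivatives are available to dominate the potential energy.

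The new ingredient is that two derivatives, and even one, are enough under \eqref{below} (Lemma \ref{L:trapping}). In Section \ref{S:positivity} we turn this into a lower bound for the interaction term associated with a smoothed version of $|x|$. Section \ref{S:long} contains long time estimates. They follow Killip and Visan \cite{KV12}, who build on Dodson \cite{Do12}. In particular, the use of $L^2_tL^1_x$, of the maximal function in time, and of a double Duhamel formula with a Gaussian weight comes from \cite{KV12}. As that paper is written for the defocusing equation, we prove what we need. In Section \ref{S:rigidity} we conclude the proofs, using a slowly varying smoothing radius, an idea due to Dodson \cite{Do15,Do19}. We keep the spatial truncation fixed while the frequency cutoff tends to $0$. This makes the commutator errors elementary; they are treated in Appendix \ref{A:errors}.

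\subsection*{Notations}
We write $\|\cdot\|_p$ for the norm of $L^p(\RR^3)$, $B(x,r)$ for the ball of center $x$ and radius $r$, and $F(z)=|z|^4z$. We fix a smooth nonincreasing function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\mu>0$, $P_{\leq\mu}$ is the Fourier multiplier $\chi(|\xi|/\mu)$ and $P_{>\mu}=1-P_{\leq\mu}$. For $M\in2^{\ZZ}$ we let $P_M=P_{\leq M}-P_{\leq M/2}$, and we set
$$|g|_*=\sup_{M}M^{-1}\|P_Mg\|_\infty.$$
The Hardy--Littlewood maximal function, in space or in time, is denoted by $\MMM$. The notation $A\lesssim B$ means $A\leq CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Once a solution with the compactness property is fixed, constants may depend on it.

\section{Preliminaries}
\label{S:preliminaries}

\subsection{Energy trapping}
Recall that $\int|\nabla W|^2=\int W^6=3E(W)$, and that the sharp Sobolev inequality \cite{Au76,Ta76} reads $\|f\|_6^6\leq\|\nabla f\|_2^6/\|\nabla W\|_2^4$. Given a real $f\in\hdot\setminus\{0\}$ and a unit vector $e$, let
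$$A_1=\frac{\int|\partial_ef|^2}{\|\nabla W\|_2^2},\qquad A_2=\frac{\int(|\nabla f|^2-|\partial_ef|^2)}{\|\nabla W\|_2^2},\qquad B=\frac{\int f^6}{\|\nabla W\|_2^2}.$$
Apply the Sobolev inequality to $f$ dilated by a factor $s$ in the direction $e$ only. This gives $B\leq s(sA_1+A_2/s)^3$. With $s^2=A_2/(2A_1)$ we obtain the classical anisotropic inequality
\begin{equation}
\label{aniso}
B\leq\frac{27}{4}A_1A_2^2.
\end{equation}

\begin{lemma}
\label{L:trapping}
Let $0<\theta<1$, and let $f\in\hdot$ be real, with $\|\nabla f\|_2\leq\|\nabla W\|_2$ and $E(f)\leq\theta E(W)$. Then, for every unit vector $e$,
$$\int f^6\leq3\theta^2\int|\partial_ef|^2\qquad\text{and}\qquad V_e(f)\geq\frac23(\theta^{-2}-1)\int f^6.$$
\end{lemma}

\begin{proof}
We may assume $f\neq0$. By \eqref{aniso},
$$\frac\theta3\geq\frac{E(f)}{\|\nabla W\|_2^2}=\frac{A_1+A_2}{2}-\frac B6\geq\frac{A_2}{2}+\frac{A_1}{2}\Big(1-\frac94A_2^2\Big).$$
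Suppose $A_2\geq2/3$. Then the last parenthesis is nonpositive. Since $A_1\leq1-A_2$, the right-hand side is at least
$$\frac12-\frac98A_2^2(1-A_2)\geq\frac12-\frac98\cdot\frac4{27}=\frac13,$$
a contradiction. Hence $A_2<2/3$, the parenthesis is positive, and $A_2\leq2\theta/3$. Now \eqref{aniso} gives $B\leq3\theta^2A_1$, which is the first inequality. The second follows by applying the first to the two vectors of an orthonormal basis of $e^\perp$.
\end{proof}

We will use that $|\nabla|g||\leq|\nabla g|$, and that the map $g\mapsto|g|$ is continuous on $\hdot$.

\subsection{Solutions with the compactness property}
The following normalization is standard (see \cite{KM06,KV10}).

\begin{lemma}
\label{L:normalization}
Assume that Theorem \ref{T:rigidity} is false. Then there exist $\delta,\delta_0>0$ and a solution $u$ with the compactness property on $[0,T_+)$, with step functions $\lambda(t)\leq1$ and $x(t)$, such that
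\begin{gather}
\label{positiveV}
V_e(|g|)\geq\delta\quad\text{for all }g\in\overline\KKK,\ |e|=1,\\
\label{constancy}
t+\delta_0\lambda(t)^2<T_+\quad\text{and}\quad\lambda(s)\approx\lambda(t)\quad\text{for }0\leq t<T_+,\ t\leq s\leq t+\delta_0\lambda(t)^2.
\end{gather}
\end{lemma}

\begin{proof}
Let $u$ be a counterexample. Since $V_e$ is invariant under scaling and translation, \eqref{positiveV} holds for some $\delta>0$. In particular $0\notin\overline\KKK$. We use the following fact. If $g_n$ and $g_n'=\lambda_n^{1/2}g_n(x_n+\lambda_n\cdot)$ stay in a compact subset of $\hdot\setminus\{0\}$, then $\lambda_n$, $1/\lambda_n$ and $x_n$ are bounded. Indeed, otherwise a subsequence of $g_n'$ would tend weakly to $0$.

Assume that $\lambda$ is unbounded. By the fact above it is locally bounded, so there are times $t_n$ with $\lambda_n:=\lambda(t_n)\geq\frac12\sup_{[0,t_n]}\lambda$ and $\lambda_n\to\infty$. The functions
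$$U_n(s,y)=\lambda_n^{1/2}\,\overline u\big(t_n-\lambda_n^2s,\,x(t_n)+\lambda_ny\big)$$
solve \eqref{CP}. After extraction $U_n(0)$ converges, and hence $U_n\to U$ in $C^0([0,s],\hdot)$ for all $s<T_+(U)$, where $U$ is a nonzero solution. Since $U_n(t_n/\lambda_n^2)$ is a rescaling of $\overline u_0$ that tends weakly to $0$, we have $\liminf t_n/\lambda_n^2\geq T_+(U)$. Thus, for $0\leq s<T_+(U)$ and large $n$, $\overline{U_n}(s)$ is a translate of an element of $\KKK$, rescaled by a factor at most $2$. By the fact above, the parameters converge along a subsequence. So $U$ has the compactness property with a bounded scale, and it satisfies \eqref{positiveV}. We replace $u$ by $U$.

The solutions with data in $\overline\KKK$ exist on a common interval $[0,\delta_0]$, on which they describe a compact subset of $\hdot\setminus\{0\}$. Together with the fact above, this gives \eqref{constancy}. It also allows us to freeze $\lambda$ and $x$ on the intervals $[t_k,t_{k+1})$, where $t_0=0$ and $t_{k+1}=t_k+\delta_0\lambda(t_k)^2$. Finally, dividing $\lambda$ by a constant only dilates $\KKK$. After these two changes \eqref{constancy} still holds, with a new $\delta_0$.
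\end{proof}

From now on, and until the end of the proof of Theorem \ref{T:rigidity}, $u$ is the solution given by Lemma \ref{L:normalization}. By compactness, there is a bounded nondecreasing function $\omega$ with $\omega(0^+)=0$ such that, for all $t$ and all $\mu,r>0$,
\begin{gather}
\label{freq_tail}
\|\nabla P_{\leq\mu}u(t)\|_2+\mu\|P_{>\mu}u(t)\|_2\leq\omega(\mu\lambda(t)),\\
\label{space_tail}
\|\nabla u(t)\|_{L^2(|x-x(t)|>r)}+\|u(t)\|_{L^6(|x-x(t)|>r)}\leq\omega(\lambda(t)/r).
\end{gather}

\subsection{Linear behavior}
We will use Bernstein's inequalities and the endpoint Strichartz estimate \cite{KT98}: if $i\partial_tz+\Delta z=G$ on an interval $I$ containing $t_0$, then
$$\|z\|_{L^\infty(I,L^2)}+\|z\|_{L^2(I,L^6)}\lesssim\|z(t_0)\|_2+\|G\|_{L^2(I,L^{6/5})}.$$

\begin{lemma}
\label{L:sobolev}
For $g\in\hdot$ and $r_j=2^jr_0$, $r_0>0$, we have
\begin{gather}
\label{refined}
\|g\|_4^2\lesssim|g|_*\|\nabla g\|_2,\qquad\|g\|_5^5\lesssim|g|_*\|\nabla g\|_2^4,\\
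\label{square_sum}
\sum_{j\in\ZZ}\ \sup_x\ r_j^{-2}\int_{B(x,r_j)}|g|^2\lesssim\|\nabla g\|_2^2.
\end{gather}
\end{lemma}

\begin{proof}
For every $M$, we have $|g|\leq|P_{\leq M}g|+|P_{>M}g|\lesssim M|g|_*+M^{-1}\MMM(\nabla g)$. Optimizing in $M$ as in \cite{He72}, we get $|g|^2\lesssim|g|_*\MMM(\nabla g)$, hence the first inequality. The second follows from $\|g\|_5^5\leq\|g\|_4^2\|g\|_6^3$. Finally,
$$r^{-1}\|P_Mg\|_{L^2(B(x,r))}\lesssim\min\big((Mr)^{1/2},(Mr)^{-1}\big)\|\nabla P_Mg\|_2,$$
and \eqref{square_sum} follows by Schur's test.
\end{proof}

\begin{lemma}
\label{L:duhamel}
Let $I=[0,T]$, $G\in L^\infty(I,L^1\cap L^{6/5})$ and $\varphi(t)=\mathbf 1_I(t)\|G(t)\|_1$. For $t_0\in\{0,T\}$, let $z_{t_0}(t)=\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds$. Then, for $t\in I$, $y\in\RR^3$ and $r>0$,
$$|z_{t_0}(t)|_*\lesssim\MMM\varphi(t),\qquad\Big|\int e^{-|x-y|^2/r^2}z_0(t,x)\overline{z_T}(t,x)\,dx\Big|\lesssim r\,(\MMM\varphi(t))^2.$$
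\end{lemma}

\begin{proof}
If $k\geq0$ is nonincreasing on $(0,\infty)$, then
\begin{equation}
\label{monotone_kernel}
\int_0^\infty k(\sigma)\varphi(t\pm\sigma)\,d\sigma\lesssim\MMM\varphi(t)\int_0^\infty k.
\end{equation}
The first inequality follows, since $\|P_Me^{i\sigma\Delta}\|_{L^1\to L^\infty}\lesssim\min(M^3,|\sigma|^{-3/2})$.

Let $\gamma(x)=e^{-|x-y|^2/r^2}$ and $\sigma,\sigma'>0$. The kernel of $e^{i\sigma'\Delta}\gamma\,e^{i\sigma\Delta}$ is a Gaussian integral, whose modulus is at most a constant times
$$(\sigma\sigma')^{-3/2}\Big|\frac1{r^2}-\frac i4\Big(\frac1\sigma+\frac1{\sigma'}\Big)\Big|^{-3/2}\lesssim k(\sigma,\sigma'):=\Big(\sigma+\sigma'+\frac{\sigma\sigma'}{r^2}\Big)^{-3/2}.$$
The integral to be estimated is thus bounded by a constant times
$$\int_0^\infty\!\!\int_0^\infty k(\sigma,\sigma')\varphi(t-\sigma)\varphi(t+\sigma')\,d\sigma\,d\sigma'.$$
(One first restricts to $\sigma,\sigma'>\eps$, then lets $\eps\to0$ using the Strichartz estimate.) Since $k$ is nonincreasing in each variable and $\iint k=2\pi r$, we conclude by applying \eqref{monotone_kernel} twice.
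\end{proof}

\section{Long time estimates}
\label{S:long}
For $\mu>0$ we write
$$w=P_{\leq\mu}u,\qquad v=P_{>\mu}u,$$
and we let
$$b(t)=|v(t)|_*,\qquad m(t)^2=\sup_{y\in\RR^3}\ \sup_{0<r\leq1/\mu}\ \frac1r\int_{B(y,r)}|v(t)|^2,\qquad K(T)=\int_0^T\lambda(t)\,dt.$$

\begin{prop}
\label{P:long}
There exists $\mu_0>0$ such that, for $0<\mu\leq\mu_0$ and $0<T<T_+$,
\begin{gather}
\label{long_low}
\sup_{0\leq t\leq T}\|\nabla w(t)\|_2\lesssim\omega(\mu\lambda(T))+\mu^{3/2}K(T)^{1/2},\\
\label{long_high}
\int_0^T\big(b(t)^2+m(t)^2\big)\,dt\lesssim K(T)+\mu^{-3}.
\end{gather}
The constants do not depend on $\mu$ or $T$.
\end{prop}

\begin{proof}
All time norms are taken on $[0,T]$, and $K=K(T)$. Let $\eps=\omega(\mu)$. By \eqref{freq_tail}, $\|\nabla w\|_2+\mu\|v\|_2\leq\eps$ at all times.

\EMPH{Step 1. Splitting of the nonlinearity}
We write $F(u)=G_0+G_1$, where $G_0=F(w)+F'(w)v$ and $F'$ is the real differential of $F$. Using $\|w\|_\infty^2\lesssim\|w\|_6\|\nabla w\|_6$, we get
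$$\|\nabla F(w)\|_{6/5}\lesssim\|w\|_6^4\|\nabla w\|_6,\qquad\|F'(w)v\|_{6/5}\lesssim\|v\|_2\|w\|_6^3\|\nabla w\|_6.$$
Hence
\begin{equation}
\label{G0}
\|\nabla P_{\leq\mu}G_0\|_{6/5}+\mu\|P_{>\mu}G_0\|_{6/5}\lesssim\eps^4\|\nabla w\|_6.
\end{equation}
Next, $|G_1|\lesssim|v|^2(|v|+|w|)^3$, so that $\varphi(t):=\mathbf 1_{[0,T]}(t)\|G_1(t)\|_1\lesssim\|v(t)\|_4^2$. Let $\eta>0$, and choose $s>0$ with $\omega(s)\leq\eta$. We split $v$ at the frequency $s/\lambda(t)$. We estimate the low part by \eqref{refined} and \eqref{freq_tail}, and the high part by the embedding $\dot H^{3/4}\subset L^4$. This gives $\|v\|_4^2\lesssim\eta\,b+(\lambda/s)^{1/2}$, and therefore
\begin{equation}
\label{G1}
\|\varphi\|_{L^2}\lesssim\eta\|b\|_{L^2}+C_\eta K^{1/2}.
\end{equation}

\EMPH{Step 2. Bounds on $w$ and $b$}
By Bernstein's inequality, $A=\|\nabla w\|_{L^2L^6}$ and $\|b\|_{L^2}$ are finite, and $\|\nabla P_{\leq\mu}G_1\|_{6/5}\lesssim\mu^{3/2}\varphi$. The Strichartz estimate from the time $T$ and \eqref{G0} give
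\begin{equation}
\label{boundA}
\|\nabla w\|_{L^\infty L^2}+A\lesssim\omega(\mu\lambda(T))+\eps^4A+\mu^{3/2}\|\varphi\|_{L^2}.
\end{equation}
For $t_0\in\{0,T\}$, Duhamel's formula reads $v=z_{t_0}+y_{t_0}$, where
$$z_{t_0}(t)=i\int_{t_0}^te^{i(t-s)\Delta}P_{>\mu}G_1\,ds,\qquad y_{t_0}(t)=e^{i(t-t_0)\Delta}v(t_0)+i\int_{t_0}^te^{i(t-s)\Delta}P_{>\mu}G_0\,ds.$$
By the Strichartz estimate and \eqref{G0},
\begin{equation}
\label{bound_y}
\mu\|y_{t_0}\|_{L^2L^6}\lesssim\omega(\mu\lambda(t_0))+\eps^4A.
\end{equation}
Since $y_T$ has frequencies at least $\mu$, we have $|y_T|_*\lesssim\mu^{-1/2}\|y_T\|_6$. By Lemma \ref{L:duhamel}, $|z_T|_*\lesssim\MMM\varphi$. As $\MMM$ is bounded on $L^2$,
\begin{equation}
\label{boundB}
\mu^{3/2}\|b\|_{L^2}\lesssim\omega(\mu\lambda(T))+\eps^4A+\mu^{3/2}\|\varphi\|_{L^2}.
\end{equation}
We add \eqref{boundA} and \eqref{boundB}, and use \eqref{G1}. Choosing $\eta$ and $\mu_0$ small, we obtain
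\begin{equation}
\label{closed}
\|\nabla w\|_{L^\infty L^2}+A+\mu^{3/2}\big(\|b\|_{L^2}+\|\varphi\|_{L^2}\big)\lesssim\omega(\mu\lambda(T))+\mu^{3/2}K^{1/2}.
\end{equation}
This proves \eqref{long_low} and the bound on $b$.

\EMPH{Step 3. Local mass}
Consider the Hilbert space $L^2(e^{-|x-y|^2/r^2}dx)$. Expanding $\langle z_0,z_T\rangle=\langle v-y_0,v-y_T\rangle$, we get
$$\|v\|^2\lesssim|\langle z_0,z_T\rangle|+\|y_0\|^2+\|y_T\|^2.$$
By H\"older's inequality, $\|y_{t_0}\|^2\lesssim r^2\|y_{t_0}\|_6^2$. Dividing by $r\leq1/\mu$ and using Lemma \ref{L:duhamel}, we deduce
$$m^2\lesssim(\MMM\varphi)^2+\mu^{-1}\big(\|y_0\|_6^2+\|y_T\|_6^2\big).$$
The bound on $m$ follows from \eqref{bound_y} and \eqref{closed}.
\end{proof}

\begin{corol}
\label{C:Kinfinite}
We have $T_+=+\infty$ and $K(T)\to+\infty$ as $T\to+\infty$.
\end{corol}

\begin{proof}
Since $\lambda\leq1$, it is enough to exclude $\int_0^{T_+}\lambda<\infty$. In that case, \eqref{constancy} gives $\lambda(t)^3\lesssim\int_t^{T_+}\lambda\to0$ as $t\to T_+$. Letting $T\to T_+$ in \eqref{long_low}, we get $\|\nabla P_{\leq\mu}u(t)\|_2\lesssim\mu^{3/2}$ for all $t$ and all $\mu\leq\mu_0$. Summing over dyadic frequencies, $\|P_{\leq\mu}u(t)\|_2\lesssim\mu^{1/2}$. Thus $u(t)\in L^2$. By conservation of mass and \eqref{freq_tail},
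$$\|u(0)\|_2=\|u(t)\|_2\lesssim\mu^{1/2}+\mu^{-1}\omega(\mu\lambda(t)).$$
Letting $t\to T_+$ and then $\mu\to0$, we obtain $u=0$, which contradicts \eqref{positiveV}.
\end{proof}

\section{Positivity of the interaction term}
\label{S:positivity}

\subsection{The weight}
\label{SS:weight}
For $f\in L^2\cap L^6$, $f\geq0$, and $r>0$, let
$$S_f(r)=\frac1{r^3}\iint_{|x-y|\leq r}f(x)^2f(y)^2\,dx\,dy.$$
There is an absolute constant $C$ such that
\begin{equation}
\label{covering}
r'\geq r/2\ \Longrightarrow\ S_f(r')\leq C\,S_f(r).
\end{equation}
Indeed, divide $\RR^3$ into cubes $Q$ of side $r/2$ and let $m_Q=\int_Qf^2$. Then $r^3S_f(r)\geq\sum m_Q^2$. On the other hand, each cube is within distance $r'$ of $O((r'/r)^3)$ cubes, so that $(r')^3S_f(r')\lesssim(r'/r)^3\sum m_Q^2$.

Let $\Lambda$ be a large absolute constant, and
$$h(r)=1-\Big(1-\frac{r}{\sqrt{1+r^2}}\Big)\chi\Big(\frac r\Lambda\Big).$$
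Let $a$ be the radial function on $\RR^3$ with $a(0)=1$ and $\partial_ra=h$. Then $a(z)=\sqrt{1+|z|^2}$ for $|z|\leq\Lambda$, and $\nabla a=z/|z|$ for $|z|\geq2\Lambda$. We have $0\leq h'\leq h/r$, since $h'=O(\Lambda^{-3})$ on $[\Lambda,2\Lambda]$. Moreover, $-\Delta^2a$ is equal to $15(1+|z|^2)^{-7/2}$ for $|z|\leq\Lambda$, is $O(\Lambda^{-5})$ for $\Lambda\leq|z|\leq2\Lambda$, and vanishes for $|z|\geq2\Lambda$.

For $\rho>0$, let $a_\rho(z)=\rho\,a(z/\rho)$. By the preceding line,
$$-\iint\Delta^2a_\rho(y-x)f(x)^2f(y)^2\geq S_f(\rho)-C\Lambda^{-2}S_f(2\Lambda\rho).$$
In view of \eqref{covering}, we can fix $\Lambda$ so large that, for all $f$ and $\rho$,
\begin{equation}
\label{mass_term}
-\iint\Delta^2a_\rho(y-x)f(x)^2f(y)^2\geq\frac12S_f(\rho).
\end{equation}
The Hessian of $a_\rho$ is
\begin{equation}
\label{hessian}
H_\rho(z)=\alpha(z)\,\mathrm{Id}+\beta(z)\,\Pi_z,\qquad\alpha(z)=\frac1\rho h'\Big(\frac{|z|}\rho\Big)\geq0,\quad\beta(z)\geq0,
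\end{equation}
where $\Pi_z$ is the orthogonal projection on $z^\perp$ and $\beta(0)=0$. We have
\begin{equation}
\label{hessian_bounds}
\alpha+\beta\approx\frac1{\rho+|z|},\qquad|\nabla H_\rho|\lesssim\frac1{(\rho+|z|)^2},\qquad\alpha\approx\frac1\rho\ \text{ for }|z|\leq\rho.
\end{equation}

\subsection{A lower bound}
Given $\rho$ and $L\geq2\Lambda\rho$, we let, for real $f$,
$$\Gamma_x[f]=\int_{B(x,L)}\Big(H_\rho(y-x)\nabla f(y)\cdot\nabla f(y)-\frac13\tr H_\rho(y-x)\,f(y)^6\Big)\,dy.$$

\begin{prop}
\label{P:positivity}
There exist $R\geq1$ and $\eta_0,c,C>0$ with the following property. Let $g\in H^1$ be within distance $\eta_0$ of $\overline\KKK$ in $\hdot$, and let $f=|g|$. Then $\int_{|x|\leq R}f^2\geq c$ and, for all $\rho\geq R$ and $L\geq2\Lambda\rho$,
\begin{equation}
\label{positivity}
\int f(x)^2\,\Gamma_x[f]\,dx\geq c\int_{|x|\leq L/2}\frac{f(x)^2}{\rho+|x|}\,dx-\frac CL\int_{|x|\leq2L}f^2-\frac1{16}S_f(\rho).
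\end{equation}
\end{prop}

\begin{proof}
The first assertion holds for large $R$ and small $\eta_0$, since $\overline\KKK$ is compact and does not contain $0$. Let $\eta>0$ be small. By compactness and \eqref{positiveV}, we can choose $R_0$ and $\eta_0$ such that
$$\|\nabla f\|_{L^2(|y|>R_0)}+\|f\|_{L^6(|y|>R_0)}\leq\eta,\qquad V_e(f)\geq\frac{3\delta}4\quad\text{for all }e.$$
Let $f_1=\chi(|\cdot|/R_0)f$ and $f_2=f-f_1$. Then $0\leq f_2\leq f$ and $\|\nabla f_2\|_2\lesssim\eta$. If $\eta$ is small, $V_e(f_1)\geq\delta/2$ for all $e$. We take $R\geq4R_0$.

\EMPH{Step 1. The compactly supported part}
For $|y|\leq2R_0$, \eqref{hessian_bounds} gives
$$|H_\rho(y-x)|\lesssim\frac1{\rho+|x|},\qquad|H_\rho(y-x)-H_\rho(x)|\lesssim\frac{R_0}{R(\rho+|x|)}.$$
The integrand of $\Gamma_x[f]-\Gamma_x[f_1]-\Gamma_x[f_2]$ is supported in $R_0\leq|y|\leq2R_0$. This difference is therefore $O(\eta^2/(\rho+|x|))$, and it vanishes for $|x|>2L$.

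Assume $|x|\leq L/2$, so that the support of $f_1$ is contained in $B(x,L)$. Let $(e_1,e_2,e_3)$ be an orthonormal basis with $e_1$ parallel to $x$. By \eqref{hessian},
\begin{multline*}
\int\Big(H_\rho(x)\nabla f_1(y)\cdot\nabla f_1(y)-\frac13\tr H_\rho(x)f_1(y)^6\Big)dy\\
=\frac{\alpha(x)}2\sum_{j=1}^3V_{e_j}(f_1)+\beta(x)V_{e_1}(f_1)\gtrsim\frac\delta{\rho+|x|}.
\end{multline*}
If $\eta$ and $R_0/R$ are small, we deduce
$$\Gamma_x[f]-\Gamma_x[f_2]\geq\frac c{\rho+|x|}\qquad\text{for }|x|\leq L/2.$$
The left-hand side is $O(1/L)$ for $L/2<|x|\leq2L$, and is $0$ for $|x|>2L$. It remains to prove that
\begin{equation}
\label{tail_goal}
\int f(x)^2\,\Gamma_x[f_2]\,dx\geq-C\eta^4S_f(\rho).
\end{equation}

\EMPH{Step 2. The small part}
Let $r_j=2^jr_0$, $0\leq j\leq k$, where $\rho/2<r_0\leq\rho$ and $r_k=L$. Fix $x$. Let $\Omega_0=B(x,r_0)$ and $\Omega_j=B(x,r_j)\setminus B(x,r_{j-1})$ for $j\geq1$. Denote by $\nabla'$ the full gradient on $\Omega_0$, and the angular gradient $\Pi_{y-x}\nabla$ on the shells. By \eqref{hessian} and \eqref{hessian_bounds}, we have on $\Omega_j$
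\begin{equation}
\label{on_shell}
H_\rho\nabla f_2\cdot\nabla f_2\gtrsim r_j^{-1}|\nabla'f_2|^2,\qquad\tr H_\rho\lesssim r_j^{-1}.
\end{equation}
Moreover, with all norms taken in $L^2(\Omega_j)$,
$$\int_{\Omega_j}f_2^6\lesssim\big(\|\nabla'f_2\|^2+r_j^{-2}\|f_2\|^2\big)^2\big(\|\nabla f_2\|^2+r_j^{-2}\|f_2\|^2\big).$$
On the ball this is Sobolev's inequality. On a shell, rescale to $r_j=1$, extend $f_2$ by reflection in the radial variable across the two boundary spheres, and apply \eqref{aniso} in spherical coordinates, with a partition of unity. Since $\|\nabla f_2\|^2+r_j^{-2}\|f_2\|^2\lesssim\eta^2$ by the H\"older and Sobolev inequalities, we obtain
$$\int_{\Omega_j}f_2^6\lesssim\eta^4\|\nabla'f_2\|^2+\eta^2r_j^{-4}\|f_2\|^4.$$
For small $\eta$, the first term is absorbed thanks to \eqref{on_shell}. Summing over $j$,
$$\Gamma_x[f_2]\geq-C\eta^2\sum_{j=0}^kr_j^{-5}\Big(\int_{B(x,r_j)}f_2^2\Big)^2.$$
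Multiply by $f(x)^2$ and integrate. Using $f_2\leq f$ in one of the two factors, we get
$$\int f(x)^2\,\Gamma_x[f_2]\,dx\geq-C\eta^2\sum_{j=0}^kS_f(r_j)\,\sup_x\ r_j^{-2}\int_{B(x,r_j)}f_2^2.$$
Now \eqref{tail_goal} follows from \eqref{covering} and \eqref{square_sum}. Taking $C\eta^4\leq1/16$ concludes the proof.
\end{proof}

\section{Rigidity}
\label{S:rigidity}
In this section we reach a contradiction. Recall that $T_+=+\infty$ and $K(T)\to\infty$. The constant $R$ is given by Proposition \ref{P:positivity}.

\subsection{A slowly varying radius}
Let $\kappa\in(0,1)$ be a small absolute constant, fixed below. For $t\geq0$ we define $\rho(t)>0$ by
$$\rho(t)^2=\sup_{s\geq0}\big(R^2\lambda(s)^2-\kappa|t-s|\big).$$
Then $\rho^2$ is $\kappa$-Lipschitz, and
\begin{equation}
\label{rho}
R\lambda(t)\leq\rho(t)\leq R,\qquad|\rho\rho'|\leq\kappa.
\end{equation}

\begin{lemma}
\label{L:gain}
There exist $c_1,C_1>0$ such that, for all $T>0$,
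$$\int_0^T\frac{\lambda(t)^2}{\rho(t)}\,dt\geq c_1K(T)-C_1.$$
\end{lemma}

\begin{proof}
In this proof, constants depend on $R$ and $\kappa$, and we may assume $\delta_0\leq1$. Given $t\in[0,T]$, choose $s\geq0$ with $R^2\lambda(s)^2-\kappa|t-s|\geq\rho(t)^2/2$. Then $t$ belongs to the interval $J_s$ of center $s$ and radius $R^2\lambda(s)^2/\kappa$, and
$$\rho(s)^2\leq\rho(t)^2+\kappa|t-s|\leq2R^2\lambda(s)^2.$$
As $\rho^2$ is $\kappa$-Lipschitz, we have $\lambda\leq\rho\lesssim\lambda(s)$ on the dilated interval $5J_s$. (All intervals are intersected with $[0,\infty)$.) By \eqref{constancy}, $\lambda\approx\lambda(s)$ on $[s,s+\delta_0\lambda(s)^2]\subset J_s$. Hence
$$\int_{5J_s}\lambda\lesssim\lambda(s)^3\lesssim\int_{J_s}\frac{\lambda^2}\rho.$$
The intervals $J_s$ cover $[0,T]$ and are contained in $[0,T+2R^2/\kappa]$. Vitali's covering lemma gives $K(T)\lesssim\int_0^{T+2R^2/\kappa}\lambda^2/\rho$. The result follows, since $\lambda^2/\rho\leq1$.
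\end{proof}

\subsection{The interaction Morawetz estimate}
Let $L\geq2\Lambda R$, and let $\mu$ be small, with $\mu\leq1/(10L)$. We keep the notations $v,w,b,m$ of Section \ref{S:long}, and we set
$$f=|v|,\qquad p=\im(\overline v\nabla v),\qquad N(t,r)=\frac1r\int_{B(x(t),r)}|v(t)|^2,$$
$$X(t,z)=\chi\Big(\frac{|z|}L\Big)\nabla a_{\rho(t)}(z),\qquad\Phi(t)=\iint|v(t,x)|^2\,X(t,y-x)\cdot p(t,y)\,dx\,dy.$$
Divide $\RR^3$ into cubes $Q$ of side $L$, and let $Q^*$ be the concentric cubes of side $5L$. Since $|X|\leq\mathbf 1_{|z|\leq2L}$, H\"older's inequality gives
\begin{equation}
\label{Phi_bounded}
|\Phi|\leq\sum_Q\|v\|^3_{L^2(Q^*)}\|\nabla v\|_{L^2(Q)}\lesssim L^3\|v\|_6^3\|\nabla v\|_2\lesssim L^3.
\end{equation}

\begin{prop}
\label{P:morawetz}
There exist $c,C>0$, independent of $L$ and $\mu$, such that for small $\mu$ and almost every $t$,
\begin{equation}
\label{morawetz}
\Phi'(t)\geq c\Big(\frac{\lambda^2}\rho+\sum_{\substack{r\in2^{\ZZ}\\R\leq r\leq L/2}}N(t,r)\Big)-C\,N(t,4L)-\big(\eps_1(L)+\eps_2(L,\mu)\big)(b^2+m^2).
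\end{equation}
Here $\eps_1(L)\to0$ as $L\to\infty$, and $\eps_2(L,\mu)\to0$ as $\mu\to0$ for each fixed $L$.
\end{prop}

\begin{proof}
\EMPH{Step 1. The identity}
We have $i\partial_tv+\Delta v+F(v)=\mathsf e$, where $\mathsf e=F(v)-P_{>\mu}F(u)$. Hence
\begin{align*}
\partial_t|v|^2&=-2\dv p+2\im(\overline v\,\mathsf e),\\
\partial_tp_k&=-2\partial_j\re(\partial_j\overline v\,\partial_kv)+\frac12\partial_k\Delta|v|^2+\frac23\partial_k|v|^6+\re(\overline{\mathsf e}\,\partial_kv-\overline v\,\partial_k\mathsf e).
\end{align*}
These hold in the sense of distributions, since $v\in C^0_tH^1_x$ and $\nabla v\in L^2_tL^6_x$ locally in time. Let $q=p/f$ (with $q=0$ where $v=0$), so that
$$\re(\partial_j\overline v\,\partial_kv)=\partial_jf\,\partial_kf+q_jq_k\quad\text{a.e.}$$
Let $D(x,y)=f(x)q(y)-f(y)q(x)$. The matrix $\nabla X$ is symmetric and even in $z$, and $\partial_tX$ is odd in $z$. Integrating by parts and symmetrizing in $(x,y)$, we obtain
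\begin{align}
\label{I1}
\Phi'={}&2\iint f(x)^2\Big(\nabla X\,\nabla f(y)\cdot\nabla f(y)-\frac13\dv X\,f(y)^6\Big)\\
\label{I2}
&-\frac12\iint\Delta\dv X\,f(x)^2f(y)^2\\
\label{I3}
&+\iint\Big(\nabla X\,D\cdot D+\frac12f(x)f(y)\,\partial_tX\cdot D\Big)+\EEE,
\end{align}
where $X$ is evaluated at $y-x$ and $\EEE$ gathers the terms containing $\mathsf e$. We prove in Appendix \ref{A:errors} that
\begin{equation}
\label{error}
|\EEE|\leq\eps_2(L,\mu)(b^2+m^2).
\end{equation}

\EMPH{Step 2. The region $|x-y|\leq L$}
Here $X=\nabla a_\rho$. This region contains the supports of $\Delta^2a_\rho$ and of $\partial_tX$, because $2\Lambda\rho\leq L$. By \eqref{mass_term}, its contribution to \eqref{I2} is at least $\frac14S_f(\rho)$.

By \eqref{hessian}, $H_\rho D\cdot D\geq\alpha|D|^2$. Also $|\partial_tX|=|\rho'|\,\alpha\,|z|/\rho$, and $\alpha\lesssim\rho^{-1}\mathbf 1_{|z|\leq2\Lambda\rho}$. By \eqref{rho}, the integrand in \eqref{I3} is at least
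$$-\frac1{16}\rho'^2\,\frac{|z|^2}{\rho^2}\,\alpha\,f(x)^2f(y)^2\geq-C\kappa^2\rho^{-3}\,\mathbf 1_{|z|\leq2\Lambda\rho}\,f(x)^2f(y)^2.$$
In view of \eqref{covering}, we can fix $\kappa$ so that the integral is at least $-\frac18S_f(\rho)$.

The contribution to \eqref{I1} is $2\int f(x)^2\Gamma_x[f]\,dx$. Since $\|\nabla w\|_2\leq\omega(\mu)$, the function $\lambda(t)^{1/2}v(t,x(t)+\lambda(t)\cdot)$ is within distance $\eta_0$ of $\KKK$ for small $\mu$. We apply Proposition \ref{P:positivity} to it, with the radii $\rho/\lambda\geq R$ and $L/\lambda$. All terms of \eqref{positivity} have the same homogeneity, so that
$$2\int f^2\,\Gamma_x[f]\,dx\geq2c\int_{B(x(t),L/2)}\frac{f^2\,dx}{\rho+|x-x(t)|}-C\,N(t,4L)-\frac18S_f(\rho).$$
The three multiples of $S_f(\rho)$ add up to $0$.

By the first assertion of Proposition \ref{P:positivity}, $\int_{B(x(t),\rho)}f^2\gtrsim\lambda^2$. Furthermore, since $\rho\leq R$, the sum of $1/r$ over dyadic $r\geq\max(R,|x-x(t)|)$ is $O(1/(\rho+|x-x(t)|))$. Hence
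$$\int_{B(x(t),L/2)}\frac{f^2\,dx}{\rho+|x-x(t)|}\gtrsim\frac{\lambda^2}\rho+\sum_{\substack{r\in2^{\ZZ}\\R\leq r\leq L/2}}N(t,r).$$

\EMPH{Step 3. The region $L<|x-y|\leq2L$}
Here $|\nabla X|\lesssim L^{-1}$ and $|\nabla^3X|\lesssim L^{-3}$. The contribution to \eqref{I1}, \eqref{I2} and \eqref{I3} is bounded by a constant times
$$\frac1L\iint_{|x-y|\leq2L}f(x)^2\big(|\nabla v|^2+|v|^6\big)(y)\,dx\,dy+S_f(2L).$$
In the double integral, the points $y\in B(x(t),L)$ contribute $O(N(t,4L))$. For the other points $y$, we bound the integral in $x$ by $2Lm^2$. By \eqref{space_tail} and $\|\nabla w\|_2\leq\omega(\mu)$, they contribute $O\big((\omega(1/L)+\omega(\mu))\,m^2\big)$.

To estimate $S_f(2L)$, write $v=v_1+v_2$ with $v_1=P_{\leq L^{-1/2}}v$, and use $f(y)^2\leq2|v_1(y)|^2+2|v_2(y)|^2$. By Young's inequality, \eqref{refined} and \eqref{freq_tail},
$$S_f(2L)\lesssim\|v_1\|_4^2\|v\|_4^2+L^{-2}m^2\|v_2\|_2^2\lesssim\omega(L^{-1/2})\,b^2+L^{-1}m^2.$$
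Together with Step 2 and \eqref{error}, this proves \eqref{morawetz}.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{T:rigidity}]
Let $T_n\to+\infty$, $K_n=K(T_n)$ and $\mu_n=K_n^{-1/3}$. By Corollary \ref{C:Kinfinite}, $\mu_n\to0$. We use the preceding results with $\mu=\mu_n$, and write $b_n,m_n,N_n$ for the corresponding quantities. By \eqref{long_high},
\begin{equation}
\label{normalized}
\frac1{K_n}\int_0^{T_n}(b_n^2+m_n^2)\,dt\leq C.
\end{equation}
For fixed $r$ and large $n$, we have $N_n(t,r)\leq m_n(t)^2$. After a diagonal extraction, the limits
$$\nu(r)=\lim_{n\to\infty}\frac1{K_n}\int_0^{T_n}N_n(t,r)\,dt\in[0,C]$$
therefore exist for all $r\in2^{\ZZ}$.

Fix a dyadic $L\geq2\Lambda R$. We integrate \eqref{morawetz} over $[0,T_n]$, divide by $K_n$, and let $n\to\infty$. By \eqref{Phi_bounded}, the left-hand side tends to $0$. By Lemma \ref{L:gain} and \eqref{normalized}, we obtain
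\begin{equation}
\label{final}
c_1+\sum_{\substack{r\in2^{\ZZ}\\R\leq r\leq L/2}}\nu(r)\leq C\,\nu(4L)+C\,\eps_1(L),
\end{equation}
with $C$ independent of $L$. The right-hand side is bounded as $L\to\infty$. Hence the series $\sum_{r\geq R}\nu(r)$ converges, and $\nu(4L)\to0$. Letting $L\to\infty$ in \eqref{final} gives $c_1\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We use the following results of Kenig and Merle \cite[Theorem 3.9, Propositions 4.1 and 4.2]{KM06}, which are proved without the radial assumption. First, the conditions \eqref{below} are preserved by the flow. Second, if some solution satisfying \eqref{below} has infinite $L^{10}$ norm on its maximal interval of existence, then there exists a nonzero solution $u$ satisfying \eqref{below} that has, after reversing time if necessary, the compactness property on $[0,T_+)$.

Consider such a solution. By \eqref{below} and the Sobolev inequality, $E(u)>0$. Since the energy is equal to $E(u)$ on $\overline\KKK$, we have $0\notin\overline\KKK$, and thus $\inf_t\int|u(t)|^6>0$. Lemma \ref{L:trapping} applies to $f=|u(t)|$ with $\theta=E(u)/E(W)$. It gives $\inf_{t,e}V_e(|u(t)|)>0$, which contradicts Theorem \ref{T:rigidity}.
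\end{proof}

\begin{proof}[Proof of Corollary \ref{C:kinetic}]
We use the following result of Killip and Visan \cite[Theorem 1.16]{KV10}, valid in all dimensions at least $3$. If there is a solution with infinite $L^{10}$ norm and $\sup_t\|\nabla u(t)\|_2<\|\nabla W\|_2$, then there is one that has the compactness property and minimizes $\sup_t\|\nabla u(t)\|_2$ among all solutions with infinite $L^{10}$ norm.

If the corollary is false, this minimal solution satisfies $\|\nabla u(t)\|_2^2\leq\theta\frac{2\sqrt2}3\|\nabla W\|_2^2$ for some $\theta<1$ and all $t$. By the small data theory, $0\notin\overline\KKK$. Applying \eqref{aniso} to $f=|u(t)|$, we get
$$\frac23B\leq\frac92A_1A_2^2\leq\frac98(A_1+A_2)^2A_2\leq\theta^2A_2.$$
Hence $V_e(|u(t)|)\geq\frac23(\theta^{-2}-1)\int|u(t)|^6$, which is bounded from below by a positive constant. This contradicts Theorem \ref{T:rigidity}.
\end{proof}

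\appendix
\section{Errors due to the frequency truncation}
\label{A:errors}
We prove \eqref{error}. In this appendix, constants may depend on $L$, but not on $\mu$ or $t$. We have
$$\EEE=\int Y\cdot\re(\overline{\mathsf e}\,\nabla v-\overline v\,\nabla\mathsf e)\,dy+2\int\im(\overline v\,\mathsf e)\,Z\,dx,$$
where
$$Y(y)=\int|v(x)|^2X(y-x)\,dx,\qquad Z(x)=\int X(y-x)\cdot p(y)\,dy.$$
The field $X$ is supported in $|z|\leq2L$ and satisfies $|X|\leq1$ and $|\nabla X|\lesssim1/|z|$, uniformly in $\rho$. For the cubes introduced before \eqref{Phi_bounded}, we have $\|v\|_{L^2(Q^*)}\lesssim m$. Using also Hardy's inequality, we deduce
\begin{equation}
\label{YZ}
\begin{gathered}
\|Y\|_\infty\lesssim m^2,\qquad\|\nabla Y\|_\infty\lesssim m,\qquad\|\nabla Y\|_{L^1(Q)}\lesssim m^2,\\
\|Z\|_{L^\infty(Q)}\lesssim m\,\|\nabla v\|_{L^2(Q^*)}.
\end{gathered}
\end{equation}
Write $\mathsf e=\mathsf e_1+\mathsf e_2$, with $\mathsf e_1=F(v)-F(u)$ and $\mathsf e_2=P_{\leq\mu}F(u)$. By Bernstein's inequalities and \eqref{refined},
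\begin{gather*}
\|\mathsf e_2\|_2\lesssim\mu,\qquad\|\nabla\mathsf e_2\|_2\lesssim\mu^2,\qquad\|v\|_2\lesssim\mu^{-1},\qquad\|v\|_5^5\lesssim b,\\
\|w\|_\infty\lesssim\mu^{1/2},\qquad\|w\|_{10}^5+\|\nabla w\|_6\lesssim\mu,\qquad\|w\|_{W^{1,6}}\lesssim\omega(\mu).
\end{gather*}

\EMPH{Step 1. Terms containing $Y$}
The contribution of $\mathsf e_2$ is at most
$$\|Y\|_\infty\big(\|\mathsf e_2\|_2\|\nabla v\|_2+\|v\|_2\|\nabla\mathsf e_2\|_2\big)\lesssim\mu\,m^2.$$
After an integration by parts, the contribution of $\mathsf e_1$ is
$$\int2Y\cdot\re(\overline{\mathsf e_1}\nabla v)+\dv Y\,\re(\overline v\,\mathsf e_1).$$
Note that
$$\re(\overline{\mathsf e_1}\nabla v)=\frac16\nabla\big(|v|^6-|u|^6\big)+\re\big(\overline{F(u)}\nabla w\big).$$
Integrating by parts once more and using \eqref{YZ}, we bound this contribution by a constant times
\begin{multline*}
\int|\nabla Y|\big(|w||v|^5+|w|^6\big)+\|Y\|_\infty\|u\|_6^5\|\nabla w\|_6\\
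\lesssim\mu^{1/2}m\,b+m^2\sum_Q\|w\|^6_{L^\infty(Q)}+\mu\,m^2.
\end{multline*}
By the Sobolev embedding on each cube, $\sum_Q\|w\|^6_{L^\infty(Q)}\lesssim\|w\|_{W^{1,6}}^6\lesssim\omega(\mu)^6$.

\EMPH{Step 2. Terms containing $Z$}
Since $\im(\overline v\,\mathsf e_1)=-|u|^4\im(\overline vw)$, we have
$$|\im(\overline v\,\mathsf e)|\lesssim|w||v|^5+|v|\big(|w|^5+|\mathsf e_2|\big).$$
As $\|Z\|_\infty\lesssim m$, the first term contributes $O(\mu^{1/2}m\,b)$. By \eqref{YZ} and the Cauchy--Schwarz inequality, the second contributes at most a constant times
$$m^2\sum_Q\big\||w|^5+|\mathsf e_2|\big\|_{L^2(Q)}\|\nabla v\|_{L^2(Q^*)}\lesssim m^2\big(\|w\|_{10}^5+\|\mathsf e_2\|_2\big)\lesssim\mu\,m^2.$$
Altogether, $|\EEE|\leq C_L\big(\mu^{1/2}+\omega(\mu)^6\big)(b^2+m^2)$, which is \eqref{error}.

\end{document}
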